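\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniformly characteristic boundary]{Kreiss' theorem for hyperbolic problems with non-uniformly characteristic boundary}
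\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Symmetric hyperbolic systems, boundary matrix of variable rank, Lopatinskii condition, Kreiss symmetrizer}
\subjclass[2020]{Primary: 35L50; Secondary: 35L04, 35S05}

\begin{abstract}
We consider symmetric hyperbolic systems with variable coefficients and characteristics of constant multiplicity, and we make no assumption on the rank of the boundary matrix $A$. The boundary may thus be characteristic on an arbitrary closed set, and the number of boundary conditions may change from point to point. The boundary conditions need not be dissipative.

We prove that the Lopatinskii condition for the frozen problems is necessary and sufficient for the maximal energy inequality, which controls the trace $|A|^{1/2}u$ in $L^2$, and that it implies solvability for all $L^2$ data. The only further hypothesis concerns straight lines in the characteristic variety. It holds for the linearized Euler equations and for the isotropic Maxwell and elasticity systems. The solution is unique if the changes of rank are transversal to the rays. The proof rests on a symmetrizer of the form $I+AQ$, which is constructed without a block decomposition.
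\end{abstract}

\maketitle

\section{Introduction}

Which boundary conditions a hyperbolic system admits depends first of all on its boundary matrix $A$. When $A$ is invertible, the answer goes back to \textsc{Kreiss} \cite{Kre} and \textsc{Sakamoto} \cite{Sak}: the maximal energy inequality holds exactly under the uniform Lopatinskii condition. \textsc{Rauch} \cite{Rau72} included initial data, and \textsc{M\'etivier} \cite{Met00} included characteristics of constant multiplicity. When $A$ is singular of constant rank, \textsc{Majda and Osher} \cite{MO} proved such a result for symmetric systems under structural assumptions on the reduced symbol; see also \textsc{Benzoni-Gavage and Serre} \cite{BS}. \textsc{Ruan and Witt} \cite{RW} studied the case $A=0$, and they single out the case of constant rank as a major open problem.

In applications, even the rank is rarely constant. It drops where inflow meets outflow, where a flow crosses the boundary at sonic speed, and where a moving wall reverses its direction. For such non-uniformly characteristic boundaries, the results known to us all concern dissipative boundary conditions. The purpose of this paper is to prove Kreiss' theorem for symmetric systems with no condition on the rank of $A$.

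\subsection{Formulation of the problem and main results}

Let $\Omega\subset\R^n$ be a bounded $C^\infty$ domain with inner unit normal $\nu$, and let $\Gamma=\R\times\partial\Omega$. We write $z=(t,\varpi)$ for the points of $\R\times\overline\Omega$ and consider
\[
 L=\partial_t+\sum_{j=1}^nA_j(z)\partial_j+B(z),
\]
where $A_j=A_j^*$ and $B$ are smooth $N\times N$ matrices. Friedrichs symmetrizable systems and smoothly moving domains reduce to this setting. Put $\cA(z,k)=\sum k_jA_j(z)$. The boundary matrix is $A(z)=\cA(z,\nu)$, and $z\in\Gamma$ is \emph{characteristic} if $\det A(z)=0$. Our first assumption is that, for $z$ near $\Gamma$ and $k\in\R^n\setminus0$,
\begin{equation}
 \text{the eigenvalues of $\cA(z,k)$ have locally constant multiplicities.}\tag{\textbf{A1}}
\end{equation}
The distinct eigenvalues, in increasing order, are then smooth in $(z,k)$ and analytic in $k$. At a characteristic point $z_0$ exactly one of them, the \emph{slow eigenvalue} $\lambda$, satisfies $\lambda(z_0,\nu)=0$.

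We call $\lambda$ \emph{curved} at $z_0$ if $\R\ni\xi\mapsto\lambda(z_0,\eta+\xi\nu)$ is non-constant for every $\eta\in\R^n\setminus\R\nu$. We call it \emph{flat} if, for all $z$ near $z_0$, it is linear in $k$ and its eigenspace is the kernel of a matrix $\Phi(z,k)$ that is smooth in $z$, polynomial in $k$, and of constant rank for $k\in\C^n\setminus0$. Our second assumption is that
\begin{equation}
 \text{at each characteristic point, $\lambda$ is either curved or flat.}\tag{\textbf{A2}}
\end{equation}
For the linearized Euler equations and for the isotropic Maxwell and elasticity systems, (A1) and (A2) hold in every fixed or moving domain. Indeed, the eigenvalues $V\cdot k\pm c|k|$ are curved, and $V\cdot k$ is flat with $\Phi=\cA-V\cdot k$.

Write $A=A_+-A_-$, where $A_\pm\geq0$ and $A_+A_-=0$. The incoming and outgoing traces of $u$ are
\[
 b_\pm u=A_\pm^{1/2}u\big|_\Gamma,\qquad bu=(b_+u,b_-u).
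\]
Thus $\langle Au,u\rangle=|b_+u|^2-|b_-u|^2$ and $|bu|=\bigl||A|^{1/2}u\bigr|$. We study the problem
\begin{equation}\label{ibvp}
\left\{\enspace
\begin{aligned}
 Lu&=f&&\text{in $(0,T)\times\Omega$},\\
 \cB u:=b_+u-R\,b_-u&=g&&\text{on $(0,T)\times\partial\Omega$},\\
 u\big|_{t=0}&=u_0.
\end{aligned}\right.
\end{equation}
Here $R$ is a continuous matrix function on $\Gamma$ with $\ran R\subset\ran A_+$ and $\ran R^*\subset\ran A_-$. The number of conditions at $z$ is the rank of $A_+(z)$. The boundary condition is dissipative when $|R|\leq1$, which we do not assume.

\begin{rem}
One may take $R=A_+^{1/2}MA_-^{1/2}$ with any continuous $M$. Where $A$ has constant rank, every condition $Mu=g$ with $\ker A\subset\ker M$ that satisfies the usual uniform Lopatinskii condition can be written as in \eqref{ibvp}, because $M$ is then invertible on $\ran A_+$.
\end{rem}

\begin{defn}
The \emph{Lopatinskii condition} holds at $z\in\Gamma$ if there is a $c>0$ such that $|\cB U(0)|\geq c\,|bU(0)|$ for all $\gamma>0$, $\tau\in\R$, $\eta\in\R^n$, and all smooth, exponentially decaying solutions of
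\begin{equation}\label{ode}
 A\,U'(x)+\bigl(\gamma+i\tau+i\cA(z,\eta)\bigr)U(x)=0,\qquad x\geq0.
\end{equation}
Here all coefficients are frozen at $z$. No uniformity in $z$ is required.
\end{defn}

\subsubsection{The energy inequality}
The main result is the following.

\begin{thm}\label{thm1}
Assume \textup{(A1)} and \textup{(A2)}. Then the following are equivalent:
\begin{enumerate}[{\rm (i)}]
\item The Lopatinskii condition holds at every point of $\Gamma$.
\item For each interval $I=[t_0,t_1]$ there is a constant $C$ such that
\begin{multline}\label{energy}
 \sup_{t\in I}\|u(t)\|+|bu|_{L^2(I\times\partial\Omega)}\\
 \leq C\Bigl(\|u(t_0)\|+\int_I\|Lu(t)\|\,dt+|\cB u|_{L^2(I\times\partial\Omega)}\Bigr)
\end{multline}
for all $u\in C^\infty(I\times\overline\Omega;\C^N)$.
\end{enumerate}
\end{thm}

\subsubsection{Existence and uniqueness}
Let $L^2_\pm$ be the space of $L^2$ functions on the lateral boundary with values in $\ran A_\pm$. A \emph{weak solution} of \eqref{ibvp} is a function $u\in L^\infty((0,T);L^2(\Omega))$ together with functions $b_\pm u\in L^2_\pm$ such that $b_+u-Rb_-u=g$ and
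\begin{equation}\label{weak}
 (u,L^*v)=(f,v)+(u_0,v(0))+\langle b_+u,b_+v\rangle_\Gamma-\langle b_-u,b_-v\rangle_\Gamma
\end{equation}
for all $v\in C^\infty([0,T]\times\overline\Omega)$ with $v(T)=0$. Such a $u$ is weakly continuous in $t$. For general $v$, \eqref{weak} holds with $(u(T),v(T))$ added on the left.

\begin{thm}\label{thm2}
Assume \textup{(A1)}, \textup{(A2)}, and the Lopatinskii condition on $\Gamma$. Then, for all $u_0\in L^2(\Omega)$, $f\in L^1((0,T);L^2(\Omega))$, and $g\in L^2_+$, problem \eqref{ibvp} has a weak solution that satisfies \eqref{energy} on $[0,T]$.
\end{thm}

Near a characteristic point, let $a=\lambda(z,\nu)$ be the slow normal speed and $X=\partial_t+\nabla_k\lambda(z,\nu)\cdot\nabla$ the corresponding ray field. By Euler's identity, $X$ is tangent to $\Gamma$ where $a=0$. For uniqueness we assume that, at each characteristic point $z_0$,
\begin{equation}
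 \text{either $Xa(z_0)\neq0$, or $a=0$ on $\Gamma$ near $z_0$.}\tag{\textbf{A3}}
\end{equation}
In the first case, the number of boundary conditions changes at $z_0$.

\begin{thm}\label{thm3}
In the situation of Theorem~\textup{\ref{thm2}}, assume also \textup{(A3)}. Then the weak solution is unique and belongs to $C([0,T];L^2(\Omega))$. It is a limit of smooth functions in all the norms that appear in \eqref{energy}.
\end{thm}

Section~\ref{example} gives a non-dissipative boundary condition for elastic waves to which all three theorems apply across a change of rank.

\subsection{Outline of the argument}

Near the boundary, $L+\gamma$ has principal part $A\partial_x+G$ with $G$ tangential. Kreiss' construction starts from $A^{-1}G$, and that of Majda and Osher from a splitting along $\ker A$. Neither survives a change of rank. Worse, the commutator of a tangential pseudodifferential operator with $A\partial_x$ contains normal derivatives that the equation does not control.

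The equation does control $\partial_x(Au)$. We therefore let pseudodifferential operators act on $Au$ only, and we look for a Hermitian symbol $Q$ such that
\[
 \Re\bigl((I+AQ)G\bigr)\geq c\gamma,\qquad A+AQA<0\ \text{ on }\ker\cB/\ker A.
\]
The main point is that $Q$ can be chosen smooth across all changes of rank.

Two explicit families of symbols satisfy a weak form of the first inequality. One comes from Friedrichs' identity applied to $\mu u+P(\xi)^{-1}Au$, where $P(\xi)=\xi A-iG$ and $\mu,\xi\in\C$. The other comes from contour integrals in the lower half-plane. If no positive combination of them had the second property, a separation argument would produce vectors $p_j\in A\ker\cB$ for which $-\sum\langle P(\xi)^{-1}p_j,p_j\rangle$ is a Herglotz function. This forces the $p_j$ to be limits of boundary values of decaying solutions, contrary to the Lopatinskii condition. Glancing roots of any order and roots at $\xi=\infty$ are handled by the same computation. The case $\det P\equiv0$ needs a separate argument, and only there is (A2) used.

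For variable rank, one cannot take the energy identity for weak solutions for granted. We carry its defect through the estimate, and we construct solutions for which the defect has the favorable sign. Under (A3) the defect vanishes.

\subsection{Comparison with other results and open problems}

For constant coefficients and symmetric systems, the Lopatinskii condition suffices without structural assumptions; see \textsc{Gu\`es, M\'etivier, Williams, and Zumbrun} \cite{GMWZ} and, for characteristic boundaries, \textsc{Eller} \cite{Ell}. For variable coefficients, an example of \textsc{M\'etivier} \cite{Met17} shows that some assumption like (A1) is needed. The closest predecessor of Theorem~\ref{thm1} is \cite{MO}. We remove the assumption of constant rank made there, and (A2) replaces the assumptions on the block structure of the reduced symbol.

The dissipative theory is due to \textsc{Friedrichs} \cite{Fri58}, \textsc{Lax and Phillips} \cite{LP}, and, for constant rank, \textsc{Rauch} \cite{Rau85}. Simple changes of rank under dissipative conditions were studied by \textsc{Rauch} \cite{Rau94}, \textsc{Nishitani and Takayama} \cite{NT98,NT00}, and \textsc{Secchi} \cite{Sec}. Scalar equations were treated by \textsc{Bardos} \cite{Bar}. Assumption (A3) and Proposition~\ref{density} are in the spirit of these papers.

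Several devices below are borrowed. The comparison with an auxiliary dissipative problem is used in \cite{GMWZ}, and the Galerkin scheme is that of \textsc{Lesaint} \cite{Les}. The separation argument is modeled on \textsc{Rantzer}'s proof \cite{Ran} of the Kalman--Yakubovich--Popov lemma. That symmetrizers determine the limits of the stable subspaces was observed by \textsc{M\'etivier and Zumbrun} \cite{MZ}.

We do not prove uniqueness without (A3), and we do not know whether it holds. Weak and strong extensions of first-order operators can differ, see \textsc{Moyer} \cite{Moy}. We also leave open whether (A2) can be dropped, and we do not discuss higher regularity.

\subsection{Notation}\label{notation}

\begin{itemize}
\item $\langle\,,\rangle$ and $|\;|$ refer to $\C^N$, and $\Re M=(M+M^*)/2$. The Moore--Penrose inverse of $M$ is $M^\dagger$.
\item $(\,,)$ and $\|\;\|$ refer to $L^2$ in spacetime, or to $L^2(\Omega)$ when the time is fixed. $\langle\,,\rangle_\Gamma$ and $|\;|_\Gamma$ refer to $L^2$ on the lateral boundary.
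\item $L^*$ is the formal adjoint of $L$. Thus $Z=L+L^*$ is a Hermitian matrix function.
\item $\varphi\in C_c^\infty(\R)$ satisfies $0\leq\varphi\leq1$ and $\varphi=1$ near $0$.
\item $\Op(q)$ and $q^w$ are the standard and Weyl quantizations in the tangential variables, the normal variable $x$ being a parameter.
\end{itemize}

All statements concern bounded time intervals. After replacing $t$ in the coefficients by a suitable function of $t$, we may assume that $A_j$, $B$, and $R$ do not depend on $t$ for $\pm t$ large. This preserves (A1), (A2), and the Lopatinskii condition.

\section{Function spaces with traces}

\subsection{The energy defect}

Let $u$ and $Lu$ belong to $L^2(\R\times\Omega)$. In local coordinates with $\Omega=\{x>0\}$, the derivative $\partial_x(Au)$ is square integrable in $x$ with values in $H^{-1}$. Hence $p=Au|_\Gamma$ exists as a distribution, and
\[
 (Lu,v)-(u,L^*v)=-\langle p,v\rangle_\Gamma,\qquad v\in C_c^\infty(\R\times\overline\Omega).
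\]

\begin{defn}
The space $W$ consists of all such $u$ for which
\[
 p=A_+^{1/2}b_+u-A_-^{1/2}b_-u
\]
with (necessarily unique) functions $b_\pm u\in L^2_\pm$. It is a Hilbert space with squared norm $\|u\|^2+\|Lu\|^2+|bu|_\Gamma^2$. The closure of $C_c^\infty(\R\times\overline\Omega)$ in $W$ is denoted by $W_0$. The \emph{defect} of $u\in W$ is
\begin{equation}\label{defect}
 D(u)=2\Re(Lu,u)-(Zu,u)+|b_+u|_\Gamma^2-|b_-u|_\Gamma^2.
\end{equation}
\end{defn}

By Green's formula, $D=0$ on $W_0$. If $\sum\chi_j^2=1$ is a real partition of unity with bounded overlap and bounded derivatives, then $\sum\chi_j\,d\chi_j=0$, and so
\begin{equation}\label{sumD}
 D(u)=\sum\nolimits_jD(\chi_ju).
\end{equation}

\subsection{Density of smooth functions}

The result of this subsection is needed only for Theorem~\ref{thm3}.

\begin{prop}\label{density}
Assume \textup{(A1)}. If $u\in W$ has compact support and \textup{(A3)} holds at the characteristic points in its support, then $u\in W_0$.
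\end{prop}

The statement is local, and in the interior it follows from Friedrichs' lemma (Appendix~\ref{psdo}). Near a boundary point, $A$ has at most one small eigenvalue, not counting multiplicity. Hence $|bu|^2$ is pointwise comparable to
\begin{equation}\label{tracenorm}
 \inf\bigl\{|Av|^2+s_{\min}(A)|v|^2\bigm|Av=p\bigr\},
\end{equation}
where $s_{\min}$ is the least singular value. This shows that $W$ and $W_0$ are invariant under changes of coordinates, under invertible linear changes of the unknown, and under multiplication of $L$ by invertible matrices. We may therefore give up symmetry in the proof.

\begin{lem}\label{smoothing}
Write $L=A\partial_x+\mathcal H$ in a boundary chart, where $\mathcal H$ is tangential with principal symbol $iH(z,\omega)$. Let $Y(z,\omega)$ be a tangential symbol of order $0$ with $AYH=HYA$. If $Y$ and $u\in W$ are compactly supported in the chart with respect to $z$, then $\Op(Y)Au\in W_0$.
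\end{lem}

\begin{proof}
Let $Y_\ve=\varphi(\ve|\omega|)Y$ and $v_\ve=\Op(Y_\ve)Au$. Then $v_\ve\in H^1$, so $v_\ve\in W_0$. The traces $\Op(Y_\ve)p$ are bounded in $L^2$. Up to terms bounded in $L^2$,
\[
 Lv_\ve=A\Op(Y_\ve)Lu+\bigl(\mathcal H\Op(Y_\ve)A-A\Op(Y_\ve)\mathcal H\bigr)u,
\]
and the operator in parentheses has order $0$ uniformly in $\ve$. Thus $v_\ve$ is bounded in $W_0$. Since it tends to $\Op(Y)Au$ in $L^2$, the claim follows.
\end{proof}

Taking for $Y$ a cutoff times $A^{-1}$ proves Proposition~\ref{density} near non-characteristic points. At the remaining points we use a normal form.

\begin{lem}\label{normalform}
Suppose that \textup{(A3)} holds at $z_0$. By the transformations just described, $L$ can be brought near $z_0$ into the form
\begin{equation}\label{nf}
 \begin{pmatrix}\partial_x+B_1\partial_s&0\\0&\alpha(s)\partial_x+\partial_s\end{pmatrix}+\sum_{j=1}^{n-1}C_j\partial_{y_j}+C_0.
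\end{equation}
Here $(x,s,y)$ are coordinates centered at $z_0$, the domain is $x>0$, and $\alpha=-\beta'$, where $\beta(s)=\pm s^2$ or $\beta=0$.
\end{lem}

\begin{proof}
Let $\ell(z,\tau,k)=\tau+\lambda(z,k)$, extended smoothly across $\Gamma$. We first find functions $\phi$ and $s$, vanishing at $z_0$, such that $\ell(z,d\phi)=0$, $Xs\neq0$, and $x=\phi-\beta(s)$ is a defining function of the domain.

Let $Xa(z_0)\neq0$. Take for $x$ the signed distance to the boundary and extend $a$ by $a=\ell(z,dx)$. Since $X$ is transversal to $\{a=0\}$, the eikonal equation has a solution with $\phi=x$ and $d\phi=dx$ on that hypersurface. Then $\phi=x+ea^2$ with $e$ smooth, and
\[
 0=\ell(z,d\phi)=a(1+2e\,Xa)+O(a^2).
\]
Hence $e(z_0)\neq0$, and we put $s=|e|^{1/2}a$.

Let $a=0$ on $\Gamma$ near $z_0$. Put $s=t-t(z_0)$ and solve the eikonal equation with the signed distance as datum on $s=0$. The conormal bundle of $\Gamma$ is invariant under the Hamilton flow of $\ell$, so $\phi=0$ on $\Gamma$. We put $x=\phi$.

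In both cases $dx$ and $ds$ are independent, because $Xx=0$ at $z_0$. Let $\sigma_L$ be the principal symbol of $-iL$. In a smooth unitary frame, $\sigma_L(d\phi)=\diag(E,0)$ with $E$ invertible. By first-order perturbation theory, the lower right block of $\sigma_L(ds)$ is a scalar matrix, equal to $Xs$ at $z_0$. Row and column operations that leave $\sigma_L(d\phi)$ unchanged thus give $\sigma_L(ds)=\diag(E',I)$. Now $\sigma_L(dx)=\diag(E+\alpha E',\alpha I)$, and it remains to multiply the first row by $(E+\alpha E')^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{density}]
Let $L$ be given by \eqref{nf} and let $u$ be supported near $z_0$. Then $A=\diag(I,\alpha I)$. By \eqref{tracenorm}, the squared trace norm is equivalent to the integral of $|p_1|^2+|p_2|^2/|\alpha(s)|$, where $p_2=0$ almost everywhere on $\{\alpha=0\}$. Let $\omega=(\sigma,\eta)$ be dual to $(s,y)$.

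\emph{Step 1.} Fix $\kappa>\sup|B_1|$ and shrink the chart so that $\kappa|\alpha|<1/2$. For $\eta=0$, the matrix $H+\xi A=\diag(\xi+\sigma B_1,\alpha\xi+\sigma)$ is invertible on the circle $|\xi|=\kappa|\sigma|$. This remains true in a cone $|\eta|\leq\delta|\sigma|$. Put
\[
 Y=\frac{\theta(z)\chi(\omega)}{2\pi i}\oint_{|\xi|=\kappa|\sigma|}(H+\xi A)^{-1}\,d\xi.
\]
Here $\theta$ is a cutoff equal to $1$ near the support of $u$. The cutoff $\chi$ is supported in the cone, vanishes near $0$, is homogeneous of degree $0$ for $|\omega|\geq1$, and equals $1$ for $\eta=0$, $|\sigma|\geq1$.

Since $A(H+\xi A)^{-1}H=H(H+\xi A)^{-1}A$, Lemma~\ref{smoothing} applies. It is thus enough to treat $v=u-\Op(Y)Au$. For $\eta=0$ and $|\sigma|\geq1$ we have $YA=\theta\diag(I,0)$, so the first block row $m$ of $\theta-YA$ vanishes there. Hence $\sigma m=m_0+\sum\eta_jm_j$ with symbols $m_j$ of order $0$. It follows that
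\begin{equation}\label{extra}
 \partial_sv_1=h_0+\sum\partial_{y_j}h_j,\qquad h_j\in L^2.
\end{equation}

\emph{Step 2.} Let $J_\ve$ be a mollifier in $y$ alone. It commutes with $A\partial_x$ and with the weight in the trace norm. By \eqref{extra} and Friedrichs' lemma, $[L,J_\ve]v\to0$ in $L^2$. So $J_\ve v\to v$ in $W$, and it is enough to treat $w=J_\ve v$. Now $\partial_yw$ and $\partial_sw_1$ belong to $L^2$, and by the equation so does $\partial_xw_1$. Therefore $(w_1,0)\in H^1\subset W_0$.

\emph{Step 3.} The function $\phi=x+\beta(s)$ is annihilated by $\alpha\partial_x+\partial_s$ and by $\partial_y$. With $\psi_\ve=1-\varphi(\phi/\ve)$ we thus have $L(0,\psi_\ve w_2)=\psi_\ve L(0,w_2)$. On the boundary, $\phi=0$ exactly where $\alpha=0$. By dominated convergence, $(0,\psi_\ve w_2)\to(0,w_2)$ in $W$. The support of $\psi_\ve w_2$ contains no characteristic point, so $(0,\psi_\ve w_2)\in W_0$.
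\end{proof}

\section{Symmetrizers of the form $I+AQ$}\label{symm}

Assume (A1) and (A2), and fix $z_0\in\Gamma$. After a rotation, $\Omega$ is locally given by $\varpi_n>h(\varpi')$. In the coordinates $x=\varpi_n-h(\varpi')$, $y=\varpi'$,
\[
 L=\partial_t+A(z)\partial_x+\sum_{j=1}^{n-1}A_j(z)\partial_{y_j}+B(z).
\]
On $\Gamma$, this $A$ is the boundary matrix times the density of the surface measure. So $R$, the Lopatinskii condition, and all $L^2$ norms are unchanged. For $\zeta=(\tau,\eta,\gamma)\in\R\times\R^{n-1}\times[0,\infty)$ and $\xi\in\C$, put
\[
 G=\gamma+i\tau+i\sum\eta_jA_j,\qquad P(\xi)=\xi A-iG.
\]

The following objects are taken at $z_0$. On $\ran A$ we have the non-degenerate Hermitian form $[p]=\langle A^\dagger p,p\rangle$, whose positive index is $n_+=\operatorname{rank}A_+$. Let $\cN=A\ker\cB$. For $\gamma>0$, let $\cE(\zeta)$ be the space of all $AU(0)$, where $U$ is a decaying solution of $AU'+GU=0$. By Lemma~\ref{frozen}, $\dim\cE(\zeta)=n_+$.

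\subsection{Admissible pairs}

Fix $\zeta_0=(\tau_0,\eta_0,\gamma_0)$ with $|\zeta_0|=1$.

\begin{defn}
An \emph{admissible pair} $(K,Q)$ consists of a constant $K\geq0$ and a smooth Hermitian matrix $Q(z,\zeta)$ such that
\[
 \Re\bigl((K+AQ)G\bigr)\geq0
\]
for all $(z,\zeta)$ near $(z_0,\zeta_0)$ with $\gamma\geq0$. Its \emph{boundary form} on $\ran A(z_0)$ is $K[p]+\langle Q(z_0,\zeta_0)p,p\rangle$.
\end{defn}

The admissible pairs form a convex cone, which contains $(1,0)$ since $\Re G=\gamma$. Multiply $AU'+GU=0$ by $K+AQ$, pair with $U$, and integrate. This gives
\begin{equation}\label{nonneg}
 K[p]+\langle Q(z_0,\zeta)p,p\rangle\geq0,\qquad p\in\cE(\zeta),
\end{equation}
for $\zeta$ near $\zeta_0$ with $\gamma>0$.

\begin{lem}\label{pair1}
Let $\mu,\xi\in\C$, and let $P(\xi)$ be invertible at $(z_0,\zeta_0)$. Put $Y=P(\xi)^{-1}$. Then the pair
\[
 K=|\mu|^2,\qquad Q=\mu Y^*+\bar\mu Y+Y^*AY
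\]
is admissible.
\end{lem}

\begin{proof}
We have $AYG=i(A-\xi AYA)=GYA$. With $M=\mu+YA$, it follows that $(K+AQ)G=M^*(\mu+AY)G=M^*GM$. The real part is $\gamma M^*M$.
\end{proof}

\begin{lem}\label{pair2}
Let $\cC$ be a circle in $\{\Im\xi<0\}$. Let $F(z,\zeta,\xi)$ be a matrix that is smooth for $(z,\zeta)$ near $(z_0,\zeta_0)$ and $\xi\in\cC$, and suppose that $FP$ is a polynomial in $\xi$. Put
\[
 Y_s=\oint_\cC e^{-is\xi}F\,d\xi,\qquad Q=-\int_0^\infty Y_s^*Y_s\,ds.
\]
Then $(0,Q)$ is admissible.
\end{lem}

\begin{proof}
The matrix $Y_s$ and its derivatives decay exponentially as $s\to\infty$. Cauchy's theorem gives $\oint e^{-is\xi}FP\,d\xi=0$, that is, $Y_sG=\partial_sY_sA$. Hence
\[
 2\Re(AQG)=-\int_0^\infty\partial_s\bigl((Y_sA)^*Y_sA\bigr)\,ds=(Y_0A)^*Y_0A\geq0.\qedhere
\]
\end{proof}

\subsection{Positive families}

We call a finite family $(p_j)$ in $\ran A(z_0)$ \emph{positive} if $\sum_jq(p_j)\geq0$ for the boundary form $q$ of every admissible pair. The next proposition is the heart of the construction.

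\begin{prop}\label{key}
Let $p$ lie in the span of a positive family $(p_j)$. If $\gamma_0>0$, then $p\in\cE(\zeta_0)$. If $\gamma_0=0$, then $[p]\geq0$.
\end{prop}

\begin{proof}
Unless stated otherwise, matrices are evaluated at $(z_0,\zeta_0)$. Let $F$ be as in Lemma~\ref{pair2} and rational in $\xi$. Positivity gives $Y_sp_j=0$ for all $j$ and all $s\geq0$. Differentiating at $s=0$, we get $\oint_\cC\xi^lFp\,d\xi=0$ for all $l\geq0$. Therefore
\begin{equation}\label{nopoles}
 \text{$F(\xi)p$ has no poles inside $\cC$.}
\end{equation}
Any finite subset of the lower half-plane can be enclosed by such a circle. If $\det P\not\equiv0$, we may take $F=P^{-1}$, and so $P^{-1}p$ has no poles in $\Im\xi<0$.

\emph{Case 1: $\gamma_0>0$.} Here $\det P\not\equiv0$, and $p\in\cE(\zeta_0)$ by Lemma~\ref{frozen}.

\emph{Case 2: $\gamma_0=0$ and $\det P\not\equiv0$.} The rational function
\[
 r_p(\xi)=\langle P(\xi)^{-1}p,p\rangle
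\]
is real on $\R$ and has no poles in the lower half-plane. So all its poles are real. Put $r=\sum_jr_{p_j}$ and $\varrho=\sum_j[p_j]$. For $Y=P(\xi)^{-1}$ we have $Y^*-Y=2i(\Im\xi)\,Y^*AY$. Lemma~\ref{pair1} thus gives
\[
 |\mu|^2\varrho+2\Re\bigl(\bar\mu\,r(\xi)\bigr)-\frac{\Im r(\xi)}{\Im\xi}\geq0,\qquad\mu\in\C,\ \xi\notin\R.
\]
Hence $\varrho\geq0$, $\Im r/\Im\xi\leq0$, and $|r|^2\leq-\varrho\,\Im r/\Im\xi$. In particular,
\begin{equation}\label{herglotz}
 |r(\xi)|\leq\varrho/|\Im\xi|.
\end{equation}
So $r$ has only simple poles and vanishes at infinity. Its residues are non-negative by the sign of $\Im r$, and $\lim_{\xi\to\infty}\xi r(\xi)\leq\varrho$. We transfer these properties to $r_p$.

Let $\xi_1$ be a real zero of $\det P$. Then $(\eta_0,\xi_1)\neq0$, since otherwise $P(\xi_1)=\tau_0I$ would be invertible. By (A1), for real $\xi$ near $\xi_1$ the matrix $P(\xi)$ has a single small eigenvalue $e(\xi)$, with orthogonal eigenprojection $\Pi(\xi)$. Thus
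\[
 r_p=\frac{|\Pi p|^2}{e}+O(1),\qquad r=\frac{\sum_j|\Pi p_j|^2}{e}+O(1).
\]
As $p$ is a combination of the $p_j$, we have $|\Pi p|^2=\vartheta\sum_j|\Pi p_j|^2$ with $0\leq\vartheta(\xi)\leq C$. So $r_p=\vartheta r+O(1)$. It follows that $r_p$ has at most a simple pole at $\xi_1$, with non-negative residue.

Next let $\xi\to+\infty$. The matrix $P(\xi)/\xi$ tends to $A$. Let $e$ and $\Pi$ now denote its small eigenvalue and the corresponding projection. By (A1),
\[
 \xi P(\xi)^{-1}=\Pi(\xi)/e(\xi)+A^\dagger+o(1),
\]
where the first term is absent if $A$ is invertible. As before,
\[
 \xi r_p(\xi)-[p]=\vartheta(\xi)\bigl(\xi r(\xi)-\varrho\bigr)+o(1),\qquad0\leq\vartheta\leq C.
\]
So $\xi r_p$ is bounded at infinity, with limit at most $[p]$. This limit is the sum of the residues of $r_p$. Hence $[p]\geq0$.

\emph{Case 3: $\gamma_0=0$ and $\det P\equiv0$.} Then $\eta_0\neq0$. The eigenvalues of $P(\xi)$ are analytic on $\R$, so one of them vanishes identically. Dividing by $\xi$ and letting $\xi\to+\infty$, we see that $z_0$ is characteristic and that this eigenvalue is $\tau_0+\lambda$ with $\lambda$ slow. So $\lambda$ is not curved, and by (A2) it is flat. Let $m$ be its multiplicity.

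We first let $(z,\zeta)$ vary near $(z_0,\zeta_0)$, and we evaluate $\lambda$ and $\Phi$ at the covector $\eta\,dy+\xi\,dx$. Write $P=P_\circ+\ell$, where $\ell=\tau-i\gamma+\lambda$ is affine in $\xi$. For real $\xi$, the matrix $P_\circ$ is Hermitian with $m$-dimensional kernel $\ker\Phi$. If $\Pi$ is the orthogonal projection onto this kernel, then $(P_\circ+s)^{-1}=s^{-1}\Pi+P_\circ^\dagger+O(s)$ as $s\to0$. Consequently,
\begin{gather*}
 \det(P_\circ+s)=s^md(s),\\
 \operatorname{adj}(P_\circ+s)=s^{m-1}M_1(s),\qquad\Phi\operatorname{adj}(P_\circ+s)=s^mM_2(s).
\end{gather*}
Here $d$, $M_1$, $M_2$ are polynomials in $(s,\xi)$ with smooth coefficients, and $d(0)\neq0$ for real $\xi$. The matrices $F_l=M_l(\ell)/d(\ell)$ satisfy $F_1P=\ell I$ and $F_2P=\Phi$.

At $(z_0,\zeta_0)$ we have $\ell\equiv0$. So Lemma~\ref{pair2} applies to $F_1$ and $F_2$, with a circle that encloses the zeros of $d(0)$ in the lower half-plane. Moreover, $F_1=\Pi$ and $F_2=\Phi P^\dagger$ at $(z_0,\zeta_0)$, where $\Pi$ and $P^\dagger=(P+\Pi)^{-1}-\Pi$ are continued from $\R$ as rational functions. By \eqref{nopoles}, neither $\Pi p$ nor $\Phi P^\dagger p$ has a pole in the lower half-plane.

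The function $\langle\Pi(\xi)p,p\rangle$ is real and finite on $\R$, hence entire. It tends to $0$ at infinity, because $\Pi(\xi)$ tends to the projection onto $\ker A$. So it vanishes, and $p\perp\ker\Phi(\xi)$ for real $\xi$. Thus the matrix obtained by adding the row $p^*$ to $\Phi(\xi)$ has rank at most $N-m$, first for real and then for all complex $\xi$. Since $\Phi(\xi)$ has rank exactly $N-m$ on $\C$, we can write $p^*=v(\xi)\Phi(\xi)$ near each point, with a holomorphic row $v$.

It follows that $\langle P^\dagger p,p\rangle=v\,\Phi P^\dagger p$ has no poles in the lower half-plane. It is real and finite on $\R$, so it is entire as well. As $P(\xi)/\xi$ has the same rank as $A$, we have $\xi\langle P^\dagger p,p\rangle\to[p]$ for $\xi\to+\infty$. A polynomial with this behavior is zero. Hence $[p]=0$.
\end{proof}

\subsection{Construction of the symmetrizer}

\begin{prop}\label{symmetrizer}
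Suppose that the Lopatinskii condition holds at $z_0$. Then there are constants $0<c\leq1$ and $C$, and a Hermitian matrix $Q(z,\zeta)$, smooth for $z$ near $z_0$ and $\zeta\neq0$, $\gamma\geq0$, and homogeneous of degree $0$ in $\zeta$, such that
\begin{equation}\label{S1}
 \Re\bigl((I+AQ)G\bigr)\geq c\gamma.
\end{equation}
Moreover, at $z=z_0$,
\begin{equation}\label{S2}
 |w_+|^2-|w_-|^2+\langle Qp,p\rangle\leq-c|w|^2+C\bigl(|w_+-Rw_-|^2+|A_+w_-|^2\bigr)
\end{equation}
for all $\zeta$ and all $w=(w_+,w_-)\in\C^{2N}$, where $p=A_+^{1/2}w_+-A_-^{1/2}w_-$.
\end{prop}

\begin{proof}
Fix $\zeta_0$. We claim that some admissible pair has a boundary form that is negative definite on $\cN$. Suppose not. Then the restrictions of the boundary forms to $\cN$ form a convex cone that is disjoint from the open convex cone of negative definite forms. A separating functional is non-negative on the non-negative forms, so it is given by $q\mapsto\sum_jq(p_j)$ with vectors $p_j\in\cN$, not all zero. These vectors form a positive family.

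If $\gamma_0>0$, then $p_j\in\cE(\zeta_0)\cap\cN=\{0\}$, a contradiction. If $\gamma_0=0$, let $E$ be a limit point of the spaces $\cE(\tau_0,\eta_0,\gamma)$ as $\gamma\to+0$. Then $\dim E=n_+$, and $E\cap\cN=\{0\}$ by the Lopatinskii condition. By \eqref{nonneg}, the family $(p_j)$ stays positive when a basis of $E$ is added. By Proposition~\ref{key}, the form $[\,\cdot\,]$ is non-negative on the span of the enlarged family. This span therefore has dimension at most $n_+$, so it equals $E$. Thus $p_j\in E\cap\cN=\{0\}$, and the claim is proved.

Add a small positive multiple of $(1,0)$ to the pair found, and normalize so that $K=1$. Then \eqref{S1} holds near $(z_0,\zeta_0)$, and
\begin{equation}\label{S3}
 [p]+\langle Q(z_0,\zeta)p,p\rangle<0,\qquad p\in\cN\setminus0,
\end{equation}
for $\zeta$ near $\zeta_0$. Both conditions are convex in $Q$. A partition of unity on the closed half-sphere and extension by homogeneity give \eqref{S1} and \eqref{S3} for all $\zeta$.

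Finally, let $w\neq0$ satisfy $w_+=Rw_-$ and $A_+w_-=0$. Write $w_-=w'+w''$ with $w'\in\ran A_-$ and $w''\in\ker A$. Then $p\in\cN$, and the left-hand side of \eqref{S2} equals $[p]+\langle Qp,p\rangle-|w''|^2<0$. Now \eqref{S2} follows by compactness.
\end{proof}

\begin{rem}
(a) Inequality \eqref{S2} persists near $z_0$ with a smaller $c$. Its left-hand side is non-negative for $w=bU(0)$, as in \eqref{nonneg}. Hence the Lopatinskii condition is open. This includes the dependence on additional parameters, which can be made part of $z$.

(b) If $|R(z_0)|<1$, one can take $Q=0$. Theorems~\ref{thm1} and~\ref{thm2} therefore need (A1) and (A2) only near the points where $|R|\geq1$. In particular, they are not needed where the boundary is totally characteristic.
\end{rem}

\subsection{An example}\label{example}

Let $\Omega$ be the unit ball in $\R^n$, $n\geq2$, and let $V\neq0$ be a small constant vector. Consider the elasticity system
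\[
 (\partial_t+V\cdot\nabla)v=\operatorname{div}\sigma,\qquad(\partial_t+V\cdot\nabla)\sigma=\tfrac12\bigl(\nabla v+\nabla v^T\bigr)
\]
for a vector $v$ and a symmetric matrix $\sigma$. The slow speed $a=V\cdot\nu$ changes sign on an equator, where $Xa=-|V|^2$. So (A1)--(A3) hold. The vectors $e_\pm=(\nu,\mp\nu\otimes\nu)/\sqrt2$ are eigenvectors of $A$ for the eigenvalues $a\pm1$. Put $R=\rho\,e_+e_-^*$. We claim that the Lopatinskii condition holds if $V$ is small and $\rho$ is near $1$. For $\rho>1$, this boundary condition is nowhere dissipative.

By Remark (a), it suffices to take $V=0$ and $\rho=1$. If the condition failed, then by \eqref{nonneg} some $p\in\cN\setminus0$ would form a positive family at some $\zeta_0$. On $\cN$ we have $[p]\leq0$, with equality only for multiples of $(0,\nu\otimes\nu)$. Proposition~\ref{key} and Lemma~\ref{frozen} then give $\gamma_0=0$ and, up to a factor, $p=(0,\nu\otimes\nu)$.

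Write $k=\eta_0+\xi\nu$ with $\eta_0\perp\nu$. If $\tau_0=0$, then $p$ is not orthogonal to $\ker P(\xi)=\{(0,\sigma)\mid\sigma k=0\}$, contrary to Case 3 above. If $\tau_0\neq0$, then $r_p\equiv0$ by \eqref{herglotz}. However,
\[
 \tau_0r_p(\xi)=1+\frac{\xi^2}{|k|^2}\Bigl(\frac{\xi^2}{\tau_0^2-|k|^2}+\frac{|\eta_0|^2}{\tau_0^2-|k|^2/2}\Bigr),
\]
which tends to $1$ or $-1$ as $\xi\to0$. This proves the claim.

\section{Proof of the main results}

Except in the proof of necessity, we assume throughout that (A1), (A2), and the Lopatinskii condition hold. The adjoint problem consists of $L^*$ and the boundary operator $b_-v-R^*b_+v$. After time reversal it has the form \eqref{ibvp}, and by Lemma~\ref{adjoint} it satisfies the same assumptions.

\subsection{The basic inequality}

\begin{prop}\label{basic}
There are positive constants $c$, $C$, $\gamma_1$ such that
\begin{equation}\label{basicineq}
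 D(u)+c\bigl(\gamma\|u\|^2+|bu|_\Gamma^2\bigr)\leq C\bigl(\gamma^{-1}\|(L+\gamma)u\|^2+|\cB u|_\Gamma^2\bigr)
\end{equation}
for all $u\in W$ and $\gamma\geq\gamma_1$.
\end{prop}

\begin{proof}
Put $f=(L+\gamma)u$. By \eqref{defect},
\begin{equation}\label{e1}
 D(u)+2\gamma\|u\|^2\leq|b_+u|_\Gamma^2-|b_-u|_\Gamma^2+C\bigl(\|u\|^2+\|f\|\|u\|\bigr).
\end{equation}
This proves the claim when $u$ vanishes near $\Gamma$.

Now let $u$ be supported in a ball of small radius $\rho$ about $z_0\in\Gamma$. We use the coordinates of Section~\ref{symm} and the matrix $Q$ of Proposition~\ref{symmetrizer}. Fix a cutoff $0\leq\theta(z)\leq1$, supported where \eqref{S1} holds and equal to $1$ near $z_0$. The symbols $Q_\ve=\theta\,\varphi(\ve|\zeta|)Q$ are bounded in the class $S^0$ of Appendix~\ref{psdo}, and
\begin{equation}\label{e2}
 \Re(AQ_\ve G)\geq-(1-c)\gamma.
\end{equation}
The equation reads $\partial_x(Au)=f-G^wu+B'u$ with a bounded matrix $B'$. The operator $Q_\ve^w$ is selfadjoint and tangentially smoothing. So, with $p=Au|_{x=0}$,
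\begin{align*}
 \langle Q_\ve^wp,p\rangle_\Gamma&=-2\Re\bigl(Q_\ve^w\partial_x(Au),Au\bigr)-\bigl((\partial_xQ_\ve)^wAu,Au\bigr)\\
 &=2\Re(AQ_\ve^wG^wu,u)+O\bigl(\|u\|^2+\|f\|\|u\|\bigr).
\end{align*}
Note that $\partial_xu$ itself does not occur. By \eqref{e2} and the sharp G{\aa}rding inequality, the first term on the right is at least $-(2(1-c)\gamma+C)\|u\|^2$, uniformly in $\ve$. Letting $\ve\to0$ and using \eqref{e1}, we obtain
\begin{equation}\label{e3}
 D(u)+2c\gamma\|u\|^2\leq\mathcal I+C\bigl(\|u\|^2+\|f\|\|u\|\bigr),
\end{equation}
where $\mathcal I=|b_+u|_\Gamma^2-|b_-u|_\Gamma^2+\langle(\theta Q)^wp,p\rangle_\Gamma$.

We freeze the coefficients in $\mathcal I$. Near $z_0$ we have $\theta Q-Q(z_0,\zeta)=\sum(z-z_0)_lQ_l$ with $Q_l\in S^0$. Hence replacing $(\theta Q)^w$ by the Fourier multiplier $Q(z_0,\zeta)$ causes an error $O(\rho+\gamma^{-1})|bu|_\Gamma^2$. The matrices $A_\pm^{1/2}$ and $R$ are continuous, and $A_+b_-u=0$. So Plancherel's theorem and \eqref{S2} give
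\[
 \mathcal I\leq\bigl(-c+o(1)+C\gamma^{-1}\bigr)|bu|_\Gamma^2+C|\cB u|_\Gamma^2,
\]
where $o(1)$ refers to $\rho\to0$. Together with \eqref{e3}, this proves \eqref{basicineq} for small $\rho$ and large $\gamma$.

The coefficients do not depend on $t$ for $\pm t$ large. So there is a partition of unity as in \eqref{sumD} such that the inequality holds for all $\chi_ju$ with the same constants. We sum over $j$. The commutators contribute $C\gamma^{-1}\|u\|^2$, which is absorbed for large $\gamma$.
\end{proof}

\subsection{Existence}

We first prescribe $b_+u=h\in L^2_+$. Let $E_1\subset E_2\subset\dots$ be finite-dimensional subspaces of $C^\infty(\overline\Omega;\C^N)$ whose union is dense in $C^1(\overline\Omega;\C^N)$. Determine $u_m(t)\in E_m$ from the linear ordinary differential equation
\begin{equation}\label{galerkin}
 (Lu_m(t),v)+\langle b_+u_m(t)-h(t),b_+v\rangle_{\partial\Omega}=(f(t),v),\qquad v\in E_m,
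\end{equation}
with the $L^2$ projection of $u_0$ as initial value. Taking $v=u_m(t)$ gives
\begin{multline}\label{galenergy}
 \frac d{dt}\|u_m\|^2+(Zu_m,u_m)+|b_+u_m-h|_{\partial\Omega}^2+|b_-u_m|_{\partial\Omega}^2\\
 =|h|_{\partial\Omega}^2+2\Re(f,u_m).
\end{multline}
For test functions with values in $E_m$, the function $u_m$ satisfies \eqref{weak} with $h$ in place of $b_+u$. So every weak limit point $u$ satisfies \eqref{weak} with $b_+u=h$ and $b_-u=\lim b_-u_m$. By \eqref{galenergy}, on $[0,T]$,
\begin{equation}\label{absorbing}
 \sup_t\|u(t)\|+|b_-u|_\Gamma\leq C_T\Bigl(\|u_0\|+\int_0^T\|f(t)\|\,dt+|h|_\Gamma\Bigr).
\end{equation}

Now let $f=0$, let $h$ have compact support in $\Gamma$, and solve \eqref{galerkin} on $\R$ with $u_m=0$ for $t\ll0$. Enlarge $\gamma_1$ so that $\gamma_1+Z\geq0$. For $\gamma\geq\gamma_1$ and $U_m=e^{-\gamma t}u_m$, \eqref{galenergy} gives
\begin{equation}\label{weighted}
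 \bigl((2\gamma+Z)U_m,U_m\bigr)+|b_-U_m|_\Gamma^2\leq|e^{-\gamma t}h|_\Gamma^2.
\end{equation}
By separability, there is one subsequence along which $(u_m,b_-u_m)$ converges weakly for all $h$. The limit $(u,b_-u)$ is linear in $h$ and vanishes before the support of $h$. We write $\cS h=b_-u$.

These maps extend by continuity to $h\in e^{\gamma t}L^2_+$. The function $U=e^{-\gamma t}u$ belongs to $W$ and satisfies $(L+\gamma)U=0$. By lower semicontinuity it also satisfies \eqref{weighted}, which says precisely that $D(U)\geq0$. So Proposition~\ref{basic} yields
\begin{equation}\label{below}
 |e^{-\gamma t}h|_\Gamma\leq C\,|e^{-\gamma t}(I-R\cS)h|_\Gamma,\qquad\gamma\geq\gamma_1.
\end{equation}

\begin{lem}\label{invert}
For large $\gamma$, the operator $I-R\cS$ is invertible on $e^{\gamma t}L^2_+$. If $g$ has compact support in $\{t\geq0\}$, then $(I-R\cS)^{-1}g=0$ for $t<0$.
\end{lem}

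\begin{proof}
Apply the same scheme backward in time to $L^*$, with the same spaces $E_m$ and with compactly supported boundary datum $h'\in L^2_-$. Let $v_m$ be its solution. Testing each scheme with the solution of the other gives
\[
 \langle b_-u_m,h'\rangle_\Gamma=\langle h,b_+v_m\rangle_\Gamma.
\]
So the backward scheme produces the adjoint $\cS^*$. By \eqref{below} for the adjoint problem, $I-R^*\cS^*$ is bounded below on $e^{-\gamma t}L^2_-$. Hence $I-\cS R$ is surjective on $e^{\gamma t}L^2_-$. Given $g$, solve $k-\cS Rk=\cS g$ and put $h=g+Rk$. Then $\cS h=k$, and so $h-R\cS h=g$. With \eqref{below}, this proves invertibility.

The operators $\mathcal K_\gamma=e^{-\gamma t}(I-R\cS)e^{\gamma t}$ on $L^2_+$ make sense for complex $\gamma$ with large real part, and a change of $\Im\gamma$ is a unitary conjugation. They are uniformly bounded, and so are their inverses. They are holomorphic in $\gamma$, as one sees by testing with compactly supported functions. Let $g'\in L^2_+$ have compact support in $\{t<0\}$. The function
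\[
 \gamma\mapsto\langle\mathcal K_\gamma^{-1}e^{-\gamma t}g,e^{\bar\gamma t}g'\rangle_\Gamma
\]
is holomorphic and independent of $\Im\gamma$, hence constant. It tends to $0$ as $\gamma\to+\infty$, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $u'$ be a Galerkin limit on $[0,T]$ with data $u_0$, $f$, and $h=0$. Extend $g'=g+Rb_-u'$ by zero, fix a large $\gamma$, and put $h=(I-R\cS)^{-1}g'$. Then $h$ vanishes for $t<0$, and its norm on $[0,T]$ is at most $Ce^{\gamma T}|g'|_\Gamma$. Let $u''$ be the solution associated with $h$ above, so that $Lu''=0$, $u''(0)=0$, and $\cB u''=g'$. Then $u=u'+u''$ is a weak solution of \eqref{ibvp}. Estimate \eqref{energy} follows from \eqref{absorbing}, with a constant that stays bounded for bounded $T$.
\end{proof}

\subsection{The energy inequality}

\begin{proof}[Proof of Theorem~\ref{thm1}]
\emph{Sufficiency.} We may take $I=[0,T]$. Let $u$ be smooth, $0<t\leq T$, $v_1\in L^2(\Omega)$, and $k\in L^2_-$. Theorem~\ref{thm2} gives a weak solution on $[0,t]$ of
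\[
 L^*v=0,\qquad b_-v-R^*b_+v=k,\qquad v(t)=v_1,
\]
with $\sup\|v\|+|bv|_\Gamma\leq C(\|v_1\|+|k|_\Gamma)$. Using $u$ as a test function, we get
\[
 (u(t),v_1)+\langle b_-u,k\rangle_\Gamma=(u(0),v(0))+(Lu,v)+\langle\cB u,b_+v\rangle_\Gamma.
\]
This bounds $u(t)$ and $b_-u$, and then also $b_+u=\cB u+Rb_-u$.

\emph{Necessity.} Let $z_0\in\Gamma$, and choose $I$ with $t_1=t(z_0)$. In the coordinates of Section~\ref{symm}, apply \eqref{energy} to $u(z)=v((z-z_0)/\ve)$ with $v\in C_c^\infty$. Divide by $\ve^{n/2}$ and let $\ve\to0$. This gives
\[
 |bv|_{L^2(t<0,\,x=0)}\leq C\Bigl(\int_{-\infty}^0\|L_0v(t)\|\,dt+|\cB v|_{L^2(t<0,\,x=0)}\Bigr),
\]
where $L_0$ is the principal part of $L$ and all coefficients are frozen at $z_0$. By truncation, the inequality extends to
\[
 v=e^{(\gamma+i\tau)t+i\eta\cdot y}\varphi(\delta|y|)U(x),
\]
where $U$ is a decaying solution of $AU'+GU=0$. The term with $L_0v$ carries an extra factor $\delta$. Letting $\delta\to0$, we obtain $|bU(0)|\leq C|\cB U(0)|$.
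\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $u$ be a weak solution with zero data, extended by zero to $t<0$. Let $T'<T$, and choose a smooth $\chi(t)$ that equals $1$ for $t\leq T'$ and vanishes near $[T,\infty)$. Then $e^{-\gamma t}\chi u\in W$, and its defect is zero by Proposition~\ref{density}. Proposition~\ref{basic} gives
\[
 \gamma\|e^{-\gamma t}\chi u\|\leq C\|e^{-\gamma t}\chi'u\|\leq C'e^{-\gamma T'}.
\]
Letting $\gamma\to\infty$, we find that $u=0$ for $t<T'$. This proves uniqueness. The same argument applies to the adjoint problem.

Next we show that the data $(Lu,\cB u,u(0))$ of smooth functions are dense in $L^1((0,T);L^2)\times L^2_+\times L^2$. Let $(v,k,v_0)\in L^\infty((0,T);L^2)\times L^2_+\times L^2$ annihilate them. Then $v$ is a weak solution of the adjoint problem with zero data, with $b_+v=k$, $b_-v=R^*k$, and $v(0)=v_0$. So $v$, $k$, and $v_0$ vanish, which proves density.

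By \eqref{energy}, smooth functions whose data converge form a Cauchy sequence in $C([0,T];L^2(\Omega))$, and their traces converge in $L^2$. The limit is a weak solution, hence the only one.
\end{proof}

\appendix

\section{Some basic material}

\subsection{The frozen problem}

We use the notation of Section~\ref{symm}, at a fixed point and with $\gamma>0$. The following facts are well known, cf.\ \cite{BS}.

\begin{lem}\label{frozen}
A vector $p\in\ran A$ belongs to $\cE(\zeta)$ if and only if $P(\xi)^{-1}p$ has no poles in $\Im\xi<0$. The form $[\,\cdot\,]$ is positive definite on $\cE(\zeta)$, and $\dim\cE(\zeta)=n_+$.
\end{lem}

\begin{proof}
For real $\xi$ we have $|P^{-1}|\leq1/\gamma$, and so $\xi P^{-1}A=I+iP^{-1}G$ is bounded. Hence the rational function $-iP^{-1}p$ has no real poles and vanishes at infinity. Its inverse Fourier transform $U$ is the only solution in $L^2(\R)$ of $AU'+GU=p\,\delta(x)$. It is a decaying exponential polynomial on each half-line, and it vanishes for $x<0$ exactly when there are no poles in $\Im\xi<0$. This proves the first claim.

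We also have $p=AU(+0)-AU(-0)$. So $\ran A=\cE+\cE'$, where $\cE'$ is the corresponding space for $x<0$. Since $\frac d{dx}\langle AU,U\rangle=-2\gamma|U|^2$, the form $[\,\cdot\,]$ is positive definite on $\cE$ and negative definite on $\cE'$. This determines the dimensions.
\end{proof}

\begin{lem}\label{adjoint}
If the Lopatinskii condition holds at a point, then it holds there for the time-reversed adjoint problem.
\end{lem}

\begin{proof}
By Lemma~\ref{frozen}, the traces of the decaying solutions form the graph $b_-U(0)=S\,b_+U(0)$ of a contraction $S(\zeta)\colon\ran A_+\to\ran A_-$. The Lopatinskii condition says that $(I-RS)^{-1}$ exists and is bounded in $\zeta$.

The adjoint equation is $AV'=G^*V$. For decaying solutions, $\langle AU,V\rangle$ is constant and hence zero. Thus $b_+V(0)=S^*b_-V(0)$, and we have to bound $(I-R^*S^*)^{-1}$. This is the adjoint of $(I-SR)^{-1}=I+S(I-RS)^{-1}R$.
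\end{proof}

\subsection{Pseudodifferential operators and mollifiers}\label{psdo}

Let $S^m$ consist of the matrix symbols $q(z,\zeta)$, $\gamma\geq1$, with $|\partial_z^\alpha\partial_{\tau,\eta}^\beta q|\leq C_{\alpha\beta}|\zeta|^{m-|\beta|}$. The following statements hold uniformly in $x$, in $\gamma$, and on bounded sets of symbols.
\begin{enumerate}[(a)]
\item If $q\in S^m$ and $m\leq0$, then $q^w$ and $\Op(q)$ have norm $O(\gamma^m)$ on $L^2$.
\item The differences $q_1^wq_2^w-(q_1q_2)^w$ and $q^w-\Op(q)$ are of one order lower than their terms.
\item If $q\in S^1$ is Hermitian and non-negative, then $q^w\geq-C$ (sharp G{\aa}rding inequality).
\end{enumerate}
See \textsc{H\"ormander} \cite[Sections 18.5 and 18.6]{Hoe}, in particular Theorem 18.6.14, for the metric $dt^2+dy^2+|\zeta|^{-2}(d\tau^2+d\eta^2)$.

Friedrichs' lemma \cite{Fri44} is used in the following form. Let $J_\ve$ be a mollifier in some of the variables, let $\partial$ be the derivative in one of these variables, and let $M$ be a bounded Lipschitz matrix function. Then $[M,J_\ve]\partial h\to0$ in $L^2$ for every $h\in L^2$.

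\end{document}
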